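\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\g}{\mathfrak{g}}\newcommand{\n}{\mathfrak{n}}
\newcommand{\nb}{\bar{\mathfrak{n}}}\newcommand{\p}{\mathfrak{p}}
\newcommand{\C}{\mathbb{C}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cH}{\mathcal{H}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\begin{document}
\title{Higher bands and Jordan blocks of Pollicott--Ruelle resonances on
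compact locally symmetric spaces of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a compact quotient of a real, complex, quaternion or Cayley
hyperbolic space. The Jordan normal form of the generator of its geodesic flow
is found at every Pollicott--Ruelle resonance, in terms of the automorphic
spectrum of $X$. Away from an explicit discrete set, the resonant states of
each band are identified with eigensections of invariant differential operators
on $X$. All Jordan blocks have size at most two. If the curvature of $X$ is not
constant, blocks of size two are present at every sufficiently negative even
integer.
\end{abstract}

Keywords: geodesic flow, Pollicott--Ruelle resonances, symmetric spaces of rank
one, Jacquet modules

Mathematics Subject Classification: 37C30, 37D40, 22E46, 43A85, 58J50.

\section{Introduction}\label{Intro}

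The decay of correlations for a chaotic flow is governed by a discrete set of
complex numbers, its {\it Pollicott--Ruelle resonances}. They are eigenvalues of
the generator of the flow on a suitable space of distributions. The generator is
not a normal operator there, so its spectral data include Jordan blocks as well
as multiplicities.

These data can rarely be computed. The classical example is the geodesic flow of
a compact hyperbolic surface. Here the resonances are expressed through the
Laplace spectrum and the genus, and Jordan blocks appear only when $1/4$ is an
eigenvalue of the Laplacian \cite{FF}, \cite{GHW1}. For real hyperbolic manifolds
of any dimension, Dyatlov, Faure and Guillarmou \cite{DFG} split the resonant
states into {\it bands}. Outside a discrete set of exceptional points they
identified each band with eigenspaces of Laplacians on symmetric tensors.

Less is known for the other spaces of rank one. The {\it first} band was
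described in \cite{GHW2} for generic parameters and in \cite{AH} for exceptional
ones. K\"uster and Weich \cite{KW} studied the first band on vector bundles,
including its Jordan blocks, and deduced that all nonreal resonances lie on
certain vertical lines. The multiplicities, but not the states or the Jordan
blocks, can also be read off from the divisors of Selberg zeta functions
\cite{BO}, \cite{Juhl}. This leaves the following problem: {\it describe the
resonant states of all bands, and the Jordan blocks at all resonances, for an
arbitrary compact locally symmetric space $X=\Gamma\backslash G/K$ of negative
curvature}.

We solve this problem, taking as given the multiplicities of irreducible
representations in $L^{2}(\Gamma\backslash G)$, which play the role of the
Laplace spectrum. Theorem \ref{ThAll} gives the Jordan normal form at every
resonance, with no exceptional set. Theorem \ref{ThBands} extends the
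correspondence of \cite{DFG} to all bands on all spaces of rank one. Theorem
\ref{ThExist} shows that the complex, quaternion and Cayley cases differ from
the case of surfaces: infinitely many Jordan blocks occur for {\it every}
lattice $\Gamma$.

The proofs use Casselman's Jacquet module \cite{Cas}, its Bruhat filtration
(cf.\ \cite{CHM}) and residues of homogeneous distributions, as in the theory of
intertwining operators \cite{KS}. Jacquet modules for groups of rank one were
studied in detail by Collingwood \cite{Coll}. Our main step is Theorem
\ref{ThJ}, which determines the nilpotent part of the flow generator on the
Jacquet module of any irreducible representation. Its proof does not use the
classification of these representations.

Sections \ref{SecRes} and \ref{SecSp} collect the facts on resonances and on
symmetric spaces that we need. In section \ref{SecJ} resonant states are
expressed through Jacquet modules. Section \ref{SecP} treats the principal
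series, and section \ref{SecN} treats irreducible representations. The
resonances are described in section \ref{SecMain}, and the spaces of nonconstant
curvature are examined one by one in section \ref{SecCases}. Section
\ref{SecCorr} restates the results for correlation functions. Two lemmas are
proved in the appendices.

\section{Resonances of geodesic flows}\label{SecRes}

Let $X$ be a closed Riemannian manifold of negative curvature, $SX$ its unit
sphere bundle and $\varphi_{t}$ the geodesic flow. Denote by $\Lambda$ the
generator of the group $f\mapsto f\circ\varphi_{-t}$. Let $E_{u}^{*}\subset
T^{*}SX$ be the annihilator of the flow direction and the unstable subbundle. The
space of {\it generalized resonant states} at $\lambda\in\C$ is
$$
\Res(\lambda)=\{u\in\cD'(SX)\,|\,\WF(u)\subset E_{u}^{*},\
(\Lambda-\lambda)^{j}u=0\ \text{for some}\ j\}.
$$

\begin{proposition}[\cite{FS}, \cite{DZ}, \cite{DFG}]\label{PrRes}
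The resolvent $(z-\Lambda)^{-1}:C^{\infty}(SX)\to\cD'(SX)$ is holomorphic for
$\RE z>0$ and extends meromorphically to $\C$. Its polar part at $\lambda$ is
$$
\sum_{j\geqslant0}\frac{(\Lambda-\lambda)^{j}\Pi_{\lambda}}{(z-\lambda)^{j+1}},
$$
where $\Pi_{\lambda}$ has finite rank and its range is $\Res(\lambda)$. In
particular $\Res(\lambda)=0$ for $\RE\lambda>0$. The same holds for sections of
a Hermitian bundle with a unitary lift of the flow.
\end{proposition}

The number $\lambda$ is a {\it resonance} if $\Res(\lambda)\ne0$. The Jordan
blocks at $\lambda$ are those of $\Lambda$ on $\Res(\lambda)$.

\section{Noncompact symmetric spaces of rank one}\label{SecSp}

Let $\mathbf{H}=G/K$ be such a space, with maximal sectional curvature $-1$.
Here $G$ is the identity component of the isometry group, so $G$ is an adjoint
group. Let $\g=\mathfrak{k}\oplus\p$ be the Cartan decomposition and
$\Lambda\in\p$ a unit vector. Put $a_{t}=\exp t\Lambda$ and $A=\{a_{t}\}$. Then
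$$
\g=\nb_{2}\oplus\nb_{1}\oplus(\mathfrak{m}\oplus\mathbb{R}\Lambda)\oplus\n_{1}\oplus\n_{2},
$$
where $\ad\Lambda$ acts on the five summands by $-2,-1,0,1,2$. The centralizer
$M$ of $\Lambda$ in $K$ is connected, and its Lie algebra is $\mathfrak{m}$. The
algebra $\n=\n_{1}\oplus\n_{2}$ is generated by $\n_{1}$, and likewise for
$\nb$. Put $q_{i}=\dim\n_{i}$ and $\rho=q_{1}/2+q_{2}$. The possible cases, with
$n\geqslant2$, are:
\begin{enumerate}
\item $\mathbf{H}^{n}(\mathbb{R})$: $q_{1}=n-1$, $q_{2}=0$, $\rho=(n-1)/2$;
\item $\mathbf{H}^{n}(\C)$: $q_{1}=2n-2$, $q_{2}=1$, $\rho=n$;
\item $\mathbf{H}^{n}(\mathbb{H})$: $q_{1}=4n-4$, $q_{2}=3$, $\rho=2n+1$;
\item $\mathbf{H}^{2}(\mathbb{O})$: $q_{1}=8$, $q_{2}=7$, $\rho=11$.
\end{enumerate}

All enveloping algebras, symmetric algebras and polynomials are complex. We
grade them by giving degree $i$ to $\n_{i}$, to $\nb_{i}$ and to the
corresponding exponential coordinates on the groups $N$ and $\bar N$. Let
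$U_{\ell}\subset U(\n)$ and $S_{\ell}\subset S(\n)$ be the components of degree
$\ell$. The $M$-module $S_{\ell}$ is self-dual. It is isomorphic to $U_{\ell}$,
to the component of degree $\ell$ in $U(\nb)$, and to the space of homogeneous
polynomials of degree $\ell$ on $N$.

Let $P=MAN$ and choose $w\in K$ with $\Ad_{w}\Lambda=-\Lambda$. The sphere $G/P$
is the union of the point $o=eP$ and the open cell $NwP/P\cong N$. Every
$x\in\bar N\setminus\{e\}$ has a unique factorization
\begin{equation}\label{Bruhat}
x=\iota(x)\,w\,m(x)\,a_{t(x)}\,n(x),\qquad \iota(x),n(x)\in N,\ m(x)\in M,
\end{equation}
and $\iota$ is a diffeomorphism of $\bar N\setminus\{e\}$ onto
$N\setminus\{e\}$.

The map $\varepsilon=\exp(\pi\mathbf{i}\ad\Lambda)$ is an automorphism of $\g$,
hence of $G$. It multiplies a homogeneous polynomial of degree $\ell$ on $N$ or
$\bar N$ by $(-1)^{\ell}$. It commutes with $\Ad_{MA}$ and $\Ad_{w}$, so it fixes
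$MA$ and $w$. Applying it to (\ref{Bruhat}) we get
\begin{equation}\label{parity}
\iota(\varepsilon x)=\varepsilon\iota(x),\qquad m(\varepsilon x)=m(x),\qquad
t(\varepsilon x)=t(x).
\end{equation}

\begin{lemma}\label{LemGauge}
There are homogeneous polynomials $\gamma$ on $\bar N$ and $\gamma'$ on $N$, of
the even degree $4\rho$, such that $\gamma(x)=e^{2\rho t(x)}$ and
$\gamma'(\iota(x))=e^{-2\rho t(x)}$ for $x\ne e$.
\end{lemma}
\begin{proof}
Let $\eta$ span the top exterior power of $\n$, and extend the Killing form $B$
to exterior powers of $\g$. The group $MN$ fixes $\eta$, the group $\bar N$ fixes
$w\eta$, and $a_{t}\eta=e^{2\rho t}\eta$. By (\ref{Bruhat}) the polynomials
$$
\gamma(x)=\frac{B(x\eta,\eta)}{B(w\eta,\eta)},\qquad
\gamma'(y)=\frac{B(yw\eta,w\eta)}{B(w\eta,\eta)}
$$
have the required values. Conjugation of $x$ by $a_{s}$ conjugates $\iota(x)$ by
$a_{s}$ and replaces $t(x)$ by $t(x)-2s$. This gives the degrees.
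\end{proof}

The hypersurface $\Sigma=\{\gamma=1\}\subset\bar N$ is compact. Polar coordinates
with respect to the dilations of $\bar N$ give $dx=r^{2\rho-1}dr\,d\omega$,
where $d\omega$ is a smooth positive $\varepsilon$-invariant measure on $\Sigma$.

From now on $\Gamma\subset G$ is a torsion-free cocompact lattice and
$X=\Gamma\backslash\mathbf{H}$. We identify $SX$ with $\Gamma\backslash G/M$ so
that $\varphi_{t}$ is the right translation by $a_{-t}$. Then the two meanings of
$\Lambda$ agree, and $\n$ spans the unstable subbundle.

\section{Resonant states and Jacquet modules}\label{SecJ}

By a {\it representation} $\pi$ we mean the dual of the Casselman--Wallach
globalization of a Harish-Chandra module $V$. Thus an irreducible unitary
representation is identified with its space of distribution vectors. The {\it
Jacquet module} $J(\pi)$ consists of the vectors of $\pi$ killed by a power of
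$\n$. We shall use the following known facts.

\begin{proposition}[\cite{Cas}, \cite{Wal}, \cite{HS}]\label{PrJ}
\begin{enumerate}
\item $J(\pi)=\bigcup_{j}(V/\n^{j}V)^{*}$, and the functor $J$ is exact.
\item The $\g$-module $J(\pi)$ has finite length and its composition factors
are highest weight modules. It is finitely generated over $U(\nb)$ and is the
direct sum of the finite dimensional generalized eigenspaces $J(\pi)_{\lambda}$
of $\Lambda$.
\item For $t>0$ and $m\in M$ with $ma_{t}$ regular, the character of $\pi$ is
$$
\Theta_{\pi}(ma_{t})=\sum_{\lambda}e^{\lambda t}\Tr\left(m\,|\,J(\pi)_{\lambda}\right).
$$
\end{enumerate}
\end{proposition}

The numbers $\lambda$ with $J(\pi)_{\lambda}\ne0$ are the {\it exponents} of
$\pi$. Let $\Xi$ be the nilpotent part of $\Lambda$, so that
$\Xi=\Lambda-\lambda$ on $J(\pi)_{\lambda}$. Since $\ad\Lambda$ is semisimple,
$\Xi$ commutes with $\g$. It also commutes with $M$ and with all morphisms of
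representations.

Let $L$ be a subquotient of a Jacquet module. The algebra $U(\nb)$ is a
Noetherian domain, so $L$ has a {\it rank} $\rk L$ over its division ring of
fractions. The rank is additive in exact sequences, and a nonzero submodule of a
free module has positive rank. The module $L$ contains a graded free submodule of
rank $\rk L$ with torsion quotient, and finitely generated torsion modules have
smaller growth than $U(\nb)$. Hence
\begin{equation}\label{rank}
\rk L=\lim_{T\to\infty}\frac{\dim L_{\geqslant-T}}{\sum_{\ell\leqslant T}\dim S_{\ell}},
\qquad L_{\geqslant-T}:=\bigoplus_{\RE\lambda\geqslant-T}L_{\lambda}.
\end{equation}
We call $\pi$ {\it large} if $\rk J(\pi)>0$.

Let $m(\pi)$ be the multiplicity of an irreducible representation $\pi$ in
$L^{2}(\Gamma\backslash G)$. It is zero if $\pi$ is not unitarizable. The first
step of the next proof is the horocyclic argument of \cite{DFG}, \cite{KW}.

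\begin{proposition}\label{PrDec}
For every $\lambda\in\C$ there is an isomorphism, commuting with $\Lambda$,
$$
\Res(\lambda)\cong\bigoplus_{\pi}\C^{m(\pi)}\otimes J(\pi)_{\lambda}^{M}.
$$
Only finitely many summands are nonzero.
\end{proposition}
\begin{proof}
Regard $u\in\Res(\lambda)$ as an $M$-invariant distribution on $\Gamma\backslash
G$. The map $Y\mapsto Yu$, $Y\in U_{\ell}$, is a generalized resonant state at
$\lambda+\ell$ for the bundle over $SX$ with fibre $U_{\ell}^{*}$. By Proposition
\ref{PrRes} it vanishes for $\ell>-\RE\lambda$. So $u$ is killed by a power of
$\n$. Conversely, let an $M$-invariant distribution be killed by powers of $\n$
and of $\Lambda-\lambda$. By microlocal elliptic regularity its wave front set
lies in $E_{u}^{*}$.

Therefore the right hand side embeds into the finite dimensional space
$\Res(\lambda)$. The embedding is onto, because a distribution on
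$\Gamma\backslash G$ is the weak sum of its components in the irreducible
summands, and these components satisfy the same equations.
\end{proof}

\section{The model for the principal series}\label{SecP}

Let $E$ be a finite dimensional $P$-module on which $\Lambda$ is semisimple. Let
$I(E)$ be the dual of the space of smooth maps $\phi:G\to E^{*}$ with
$\phi(gp)=p^{-1}\phi(g)$, $p\in P$. Evaluation at $e$ embeds $E$ into $I(E)$ as a
$P$-module. By Frobenius reciprocity, every $P$-map from $E$ to the dual of a
smooth Fr\'echet $G$-module extends to a $G$-map defined on $I(E)$.

The distributions supported at $o$ form a submodule $\cD(E)\subset J(I(E))$. It
is the generalized Verma module $U(\nb)\otimes E$, so $\Lambda$ is semisimple on
it. An element of $J(I(E))$ restricts on the open cell to an $E$-valued
polynomial on $N$. The operator $\Lambda$ is semisimple on these polynomials as
well. Hence
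\begin{equation}\label{square}
\Xi J(I(E))\subset\cD(E),\qquad\Xi\cD(E)=0.
\end{equation}

Let $(\sigma,V_{\sigma})$ be an irreducible representation of $M$ and
$\nu\in\C$. Let $E_{\sigma,\nu}$ be the space $V_{\sigma}$, on which $N$ acts
trivially and $\Lambda$ acts by $\nu-\rho$. Then
$I(\sigma,\nu):=I(E_{\sigma,\nu})$ is the principal series. It consists of the
$V_{\sigma}$-valued distributions $f$ on $G$ with
$$
f(gma_{t}n)=e^{-(\nu+\rho)t}\sigma(m)^{-1}f(g).
$$
For smooth $f$ the pairing with $\phi$ is $\int_{\bar N}\langle
f(x),\phi(x)\rangle dx$.

Put $\cD=\cD(E_{\sigma,\nu})$. Let $\cP$ be the space of sections $F$ over the
open cell such that $y\mapsto F(yw)$ is a polynomial on $N$. The degree of $F$ is
the degree of this polynomial. The nonzero eigenspaces of $\Lambda$ are the
$M$-modules
\begin{equation}\label{weights}
\cD_{\nu-\rho-\ell}\cong S_{\ell}\otimes\sigma,\qquad
\cP_{-\nu-\rho-\ell}\cong S_{\ell}\otimes w\sigma,\qquad\ell=0,1,2,\dots
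\end{equation}
So $\rk\cD=\rk\cP=\dim\sigma$ by (\ref{rank}). On $\Sigma$ we have
\begin{equation}\label{onSigma}
F(x)=\sigma(m(x))^{-1}F(\iota(x)w).
\end{equation}
For a test function $\phi$, let $\phi_{j}$ be the homogeneous term of degree $j$
in the Taylor series of $\phi|_{\bar N}$ at $e$. We put $\phi_{j}=0$ if $j$ is
not a nonnegative integer.

\begin{proposition}\label{PrP}
Restriction to the open cell gives an exact sequence
$$
0\to\cD\to J(I(\sigma,\nu))\to\cP\to0 .
$$
The operator $\Xi$ induces a homomorphism $\bar\Xi:\cP\to\cD$. For $F$
homogeneous of degree $\ell$,
\begin{equation}\label{residue}
(\bar\Xi F)(\phi)=\int_{\Sigma}\langle F,\phi_{2\nu+\ell}\rangle\,d\omega .
\end{equation}
If $\nu\notin\Z$, then $\bar\Xi=0$.
\end{proposition}
\begin{proof}
Put $\mu=-\nu-\rho-\ell$, so that $\Lambda F=\mu F$. Choose $\chi\in
C_{c}^{\infty}(N)$ equal to $1$ near $e$, and put
$\chi_{t}(y)=\chi(a_{-t}ya_{t})$. The section
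$$
h=(\Lambda-\mu)(\chi F)=\left(\partial_{t}\chi_{t}|_{t=0}\right)F
$$
is smooth and compactly supported in $\bar N\setminus\{e\}$. Taylor's formula
gives, as $t\to+\infty$,
$$
(a_{t}h)(\phi)=e^{(\nu-\rho)t}\int_{\bar N}\langle h(x),\phi(a_{t}xa_{-t})\rangle dx
\sim\sum_{j\geqslant0}e^{(\nu-\rho-j)t}\int_{\bar N}\langle h,\phi_{j}\rangle dx .
$$
Hence $u(z)=\int_{0}^{\infty}e^{-zt}a_{t}h\,dt$ extends meromorphically to $\C$
with simple poles, and $(z-\Lambda)u(z)=h$. Write
$u(z)=u_{-1}/(z-\mu)+u_{0}+\dots$. Then
$$
u_{-1}(\phi)=\int_{\bar N}\langle h,\phi_{2\nu+\ell}\rangle dx,\qquad
(\Lambda-\mu)(\chi F+u_{0})=u_{-1}\in\cD_{\mu}.
$$

On the open cell the integral $u(\mu)$ converges, and there $\chi
F+u_{0}=\lim_{t\to\infty}\chi_{t}F=F$. A power of $\n$ therefore maps $\chi
F+u_{0}$ into $\cD$, and a higher power kills it. This proves exactness and the
equality $\bar\Xi F=u_{-1}$. The measure $\langle F,\phi_{2\nu+\ell}\rangle dx$ is
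invariant under dilations, and the integral of $\partial_{t}\chi_{t}|_{t=0}$ along
each orbit of $A$ is $1$. So polar coordinates give (\ref{residue}).

If $2\nu\notin\Z$, the integrand in (\ref{residue}) is zero. If $2\nu$ is odd,
the integrand is odd under $\varepsilon$ by (\ref{parity}) and (\ref{onSigma}).
\end{proof}

For integral $\nu$ the map $\bar\Xi$ is bijective up to modules of rank zero. The
proof is in appendix \ref{AppA}.

\begin{lemma}\label{LemKey}
If $\nu\in\Z$, then the kernel and the cokernel of $\bar\Xi$ have rank zero.
\end{lemma}

Suppose that all eigenvalues of $\Lambda$ on $E$ lie in $\rho+\Z$. Since
$2\rho\in\Z$, the composition factors of $E$ are modules $E_{\sigma,\nu}$ with
$\nu\in\Z$. For a submodule $E'\subset E$, the module $\Xi J(I(E))$ contains $\Xi
J(I(E'))$. By exactness of $J$ the quotient maps onto $\Xi J(I(E/E'))$. Lemma
\ref{LemKey} and induction give $\rk\Xi J(I(E))\geqslant\dim E=\rk\cD(E)$. Together
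with (\ref{square}) this yields
\begin{equation}\label{coker}
\rk\left(\cD(E)/\Xi J(I(E))\right)=0 .
\end{equation}

\section{Jordan blocks for irreducible representations}\label{SecN}

\begin{theorem}\label{ThJ}
Let $\pi$ be an irreducible representation of $G$.
\begin{enumerate}
\item $\Xi^{2}=0$ on $J(\pi)$. Moreover $\Xi=0$ on $J(\pi)_{\lambda}$ unless
$\lambda\in\{-\rho,-\rho-1,\dots\}$.
\item $\Xi\ne0$ if and only if $\pi$ is large and its exponents lie in
$\rho+\Z$.
\item In that case $L_{\pi}:=\Xi J(\pi)$ is a simple $\g$-module, torsion-free
over $U(\nb)$. It is the only composition factor of $J(\pi)$ of positive rank,
and it occurs exactly twice.
\end{enumerate}
\end{theorem}
\begin{proof}
By Casselman's subrepresentation theorem \cite{Wal} we may assume that
$\pi\subset I(\sigma,\nu)$. Put $\cD_{\pi}=J(\pi)\cap\cD$. Below, the kernel and
the image of $\Xi$ are taken in $J(\pi)$. By (\ref{square}),
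$$
\im\Xi\subset\cD_{\pi}\subset\ker\Xi ,
$$
so $\Xi^{2}=0$. Suppose that $\Xi\ne0$ on $J(\pi)_{\lambda}$. Then $\nu\in\Z$ by
Proposition \ref{PrP}, so all exponents lie in $\rho+\Z$. Both $\cD_{\lambda}$
and $\cP_{\lambda}$ are nonzero, so $\lambda\leqslant-\rho-|\nu|$ by
(\ref{weights}). Also $\im\Xi$ is a nonzero submodule of the free module $\cD$.
Hence it is torsion-free and $\pi$ is large. This proves the first assertion and
the necessity in the second.

Now let $\pi$ be large with exponents in $\rho+\Z$. Then $\nu\in\Z$ by
(\ref{weights}). The module $\ker\Xi/\cD_{\pi}$ embeds into $\ker\bar\Xi$, so it
has rank zero by Lemma \ref{LemKey}.

For large $T$ the space $E=(\cD_{\pi})_{\geqslant-T}$ is a finite dimensional
$P$-module that generates $\cD_{\pi}$. Extend the inclusion $E\subset\pi$ to a
morphism $\Phi:I(E)\to\pi$. It maps $\cD(E)$ onto $\cD_{\pi}$ and $\Xi J(I(E))$
into $\im\Xi$. By (\ref{coker}), $\cD_{\pi}/\im\Xi$ has rank zero. Therefore
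\begin{equation}\label{half}
\rk(\ker\Xi/\im\Xi)=0,\qquad\rk J(\pi)=2\rk\im\Xi ,
\end{equation}
because $J(\pi)/\ker\Xi\cong\im\Xi$. Since $\pi$ is large, $\Xi\ne0$.

Finally let $L$ be a simple submodule of $\im\Xi$. Repeat the construction with
$E=L_{\geqslant-T}\ne0$. The morphism $\Phi$ is nonzero and $\pi$ is irreducible,
so by exactness $\Phi$ maps $J(I(E))$ onto $J(\pi)$. By (\ref{square}),
$$
\im\Xi=\Phi\left(\Xi J(I(E))\right)\subset\Phi(\cD(E))=L .
$$
Thus $\im\Xi$ is simple. The assertion on composition factors now follows from
(\ref{half}).
\end{proof}

\begin{remark}
Characters of distinct simple highest weight modules are linearly independent.
By Proposition \ref{PrJ} and (\ref{rank}), the character $\Theta_{\pi}$ therefore
decides whether $\Xi\ne0$, and it determines the module $L_{\pi}$.
\end{remark}

\section{Resonances of the space $X$}\label{SecMain}

\subsection{The Jordan normal form}

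The series in Proposition \ref{PrJ} converges uniformly in $m$. Define
nonnegative integers $c_{\pi}(\lambda)$ by
$$
\int_{M}\Theta_{\pi}(ma_{t})\,dm=\sum_{\lambda}c_{\pi}(\lambda)e^{\lambda t},
\qquad t>0,
$$
where $dm$ has total mass one. Then $c_{\pi}(\lambda)=\dim J(\pi)^{M}_{\lambda}$.
Taking $M$-invariants is exact, so Proposition \ref{PrDec} and Theorem \ref{ThJ}
give the following result.

\begin{theorem}\label{ThAll}
For every $\lambda\in\C$,
$$
\dim\Res(\lambda)=\sum_{\pi}m(\pi)c_{\pi}(\lambda).
$$
All Jordan blocks at $\lambda$ have size one or two. The number of blocks of size
two is
\begin{equation}\label{count}
b(\lambda)={\sum_{\pi}}'\,m(\pi)\dim(L_{\pi})^{M}_{\lambda},
\end{equation}
where the sum runs over the large irreducible representations with exponents in
$\rho+\Z$. In particular $b(\lambda)=0$ unless
$\lambda\in\{-\rho,-\rho-1,\dots\}$.
\end{theorem}

\begin{remark}
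The same proof applies to the bundle over $SX$ associated with a unitary
$M$-module $W$. One replaces $(\cdot)^{M}$ by $(\cdot\otimes W)^{M}$ and inserts
the character of $W$ into the integral.
\end{remark}

\subsection{The bands}

Recall two facts on the principal series of our adjoint groups \cite{SV},
\cite{Coll}. The representation $I(\sigma,\nu)$ is irreducible if
$\nu\notin\rho+\Z$. In this case the only other parameter that gives an equivalent
representation is $(w\sigma,-\nu)$.

For each $\sigma$ fix an irreducible $K$-module $V_{\tau}$ that contains $\sigma$
exactly once. A lowest $K$-type of $I(\sigma,\nu)$ has this property \cite{Vog}.
The algebra $U(\g)^{K}$ acts on the line $\Hom_{K}(V_{\tau},I(\sigma,\nu))$ by a
character $\chi_{\sigma,\nu}$. It also acts by invariant differential operators
on the space $\Hom_{K}(V_{\tau},C^{\infty}(\Gamma\backslash G))$ of sections of a
vector bundle over $X$. Let $\cE(\sigma,\nu)$ be the space of sections $f$ with
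$$
Df=\chi_{\sigma,\nu}(D)f,\qquad D\in U(\g)^{K}.
$$
For the Casimir element this equation reads
$$
\nabla^{*}\nabla f=\left(\rho^{2}-\nu^{2}+c(\tau)-c(\sigma)\right)f,
$$
where $c(\tau)$ and $c(\sigma)$ are the nonnegative Casimir eigenvalues of $K$ and
$M$, for the invariant form on $\g$ that extends the metric.

If an irreducible representation contains $\tau$, then its multiplicity space is
a simple $U(\g)^{K}$-module, which determines the representation \cite{LM}. Hence
\begin{equation}\label{mult}
\dim\cE(\sigma,\nu)=m(I(\sigma,\nu)),\qquad\nu\notin\rho+\Z .
\end{equation}

Let $\Res^{\ell}(\lambda)$ be the space of states in $\Res(\lambda)$ killed by
$U_{\ell+1}$, and put $\Res^{-1}(\lambda)=0$. These spaces form an increasing
exhaustive filtration of $\Res(\lambda)$. Its successive quotients are the {\it
bands}. Let $d_{\ell}(\sigma)$ be the multiplicity of $\sigma$ in $S_{\ell}$.

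\begin{theorem}\label{ThBands}
Let $\lambda\notin\Z\cup(\rho+\Z)$. For every $\ell\geqslant0$, differentiation by
$U_{\ell}$ followed by integration over the fibres of $SX\to X$ gives an
isomorphism
\begin{equation}\label{bands}
\Res^{\ell}(\lambda)/\Res^{\ell-1}(\lambda)\cong
\bigoplus_{\sigma}\C^{d_{\ell}(\sigma)}\otimes\cE(\sigma,\lambda+\rho+\ell).
\end{equation}
\end{theorem}
\begin{proof}
Put $\nu_{\ell}=\lambda+\rho+\ell$. Then $\nu_{\ell}\ne0$ and
$\nu_{\ell}\notin\rho+\Z$. There are no Jordan blocks of size two at $\lambda$, by
Theorem \ref{ThAll}. So for $u\in\Res^{\ell}(\lambda)$ and $Y\in U_{\ell}$ the
distribution $Yu$ is killed by $\n$ and by $\Lambda-\lambda-\ell$. Decomposing
$U_{\ell}$ under $M$, we obtain an injection
$$
\Res^{\ell}(\lambda)/\Res^{\ell-1}(\lambda)\to\bigoplus_{\sigma}\C^{d_{\ell}(\sigma)}
\otimes\Hom_{P}\left(E_{\sigma,\nu_{\ell}},\cD'(\Gamma\backslash G)\right).
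$$

Such a $P$-map $j$ extends to a $G$-map on $I(\sigma,\nu_{\ell})$. Up to a
constant, the restriction of this extension to $V_{\tau}$ is the fibre integral
$$
\xi\mapsto\int_{K}k\,j\left(\mathrm{pr}(k^{-1}\xi)\right)dk ,
$$
where $\mathrm{pr}:V_{\tau}\to V_{\sigma}$ is the projection. The restriction is
smooth by ellipticity and belongs to $\cE(\sigma,\nu_{\ell})$. It determines $j$,
since $I(\sigma,\nu_{\ell})$ is irreducible. So the map (\ref{bands}) is defined
and injective.

It remains to compare dimensions. Let $\pi\subset I(\sigma,\nu)$ be irreducible
with $J(\pi)_{\lambda}\ne0$. By (\ref{weights}), $\nu=\pm\nu_{\ell}$ for some
$\ell$. Hence $\pi=I(\sigma,\nu)$, and $\pi$ has exactly two parameters,
$(\sigma,\nu)$ and $(w\sigma,-\nu)$. By Proposition \ref{PrP} and
(\ref{weights}), the number $\dim J(\pi)^{M}_{\lambda}$ is the sum of
$d_{\ell}(\sigma')$ over those of these parameters that have the form
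$(\sigma',\nu_{\ell})$. Proposition \ref{PrDec} and (\ref{mult}) give
$$
\dim\Res(\lambda)=\sum_{\ell}\sum_{\sigma}d_{\ell}(\sigma)\dim\cE(\sigma,\nu_{\ell}).
$$
Therefore all the injections (\ref{bands}) are bijective.
\end{proof}

For $\mathbf{H}^{n}(\mathbb{R})$ this is the correspondence of \cite{DFG}. In the
other cases $\rho\in\Z$, so Theorem \ref{ThBands} covers all $\lambda\notin\Z$.

\section{Spaces of nonconstant curvature}\label{SecCases}

In this section $q_{2}>0$. We list the $M$-modules $S_{\ell}$ that enter
(\ref{bands}), and we prove that the sum (\ref{count}) does not vanish.

\begin{theorem}\label{ThExist}
Let $\mathbf{H}$ be $\mathbf{H}^{n}(\C)$ or $\mathbf{H}^{n}(\mathbb{H})$ with
$n\geqslant2$, or $\mathbf{H}^{2}(\mathbb{O})$. There are constants $c>0$ and
$j_{0}$, depending only on $\mathbf{H}$, such that for every compact quotient $X$
$$
b(-2j)\geqslant c\,(j-j_{0})\vol X,\qquad j\geqslant j_{0}.
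$$
\end{theorem}

We need the following lemma, which is proved in appendix \ref{AppB}.

\begin{lemma}\label{LemGrowth}
Let $\pi$ be an irreducible unitary representation of Gelfand--Kirillov dimension
$\dim\n$ that has a nonzero $M$-fixed $K$-finite vector. Then $J(\pi)$ has a
composition factor $L$ with $\rk L>0$ and $L^{M}\ne0$.
\end{lemma}

The group $K$ contains a Cartan subgroup of $G$. Fix a positive system of compact
roots. In each case we shall exhibit the highest weight $\kappa$ of an irreducible
$K$-submodule of $S(\p)$ with two properties:
\begin{itemize}
\item[(a)] $\langle\kappa,\beta\rangle\ne0$ for all noncompact roots $\beta$;
\item[(b)] $\dim K_{\C}\p^{+}=\dim\n$, where $\p^{+}\subset\p_{\C}$ is the sum of
the root spaces with $\langle\kappa,\beta\rangle>0$.
\end{itemize}
Highest weights occurring in $S(\p)$ form a semigroup, since highest weight
vectors can be multiplied. Each corresponding $K$-module has an $M$-fixed vector,
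because $K/M$ is the unit sphere of $\p$. The decompositions of spherical
harmonics used below can be found in \cite{JW}, \cite{John}.

\subsection{The space $\mathbf{H}^{n}(\C)$}

Here $K=\mathrm{U}(n)$ and $M=\mathrm{U}(n-1)$. Let $\cH^{p,q}$ be the space of
harmonic polynomials of bidegree $(p,q)$ on $\n_{1}=\C^{n-1}$. It is irreducible,
except that it is zero when $n=2$ and $pq\ne0$. We have
$$
\sum_{\ell}S_{\ell}s^{\ell}=\frac1{(1-s^{2})^{2}}\sum_{p,q}\cH^{p,q}s^{p+q}.
$$
For $\sigma=\cH^{p,q}$ one can take for $V_{\tau}$ the trace-free symmetric
tensors of type $(p,q)$ on $\C^{n}$. Theorem \ref{ThBands} gives, for
$\lambda\notin\Z$,
$$
\dim\Res(\lambda)=\sum_{p,q,j\geqslant0}(j+1)\dim\cE(\cH^{p,q},\lambda+n+p+q+2j).
$$

The noncompact roots are $\pm(e_{i}-e_{0})$, $1\leqslant i\leqslant n$. The module
$\p_{\C}=\C^{n}\oplus(\C^{n})^{*}$ has highest weights $e_{1}-e_{0}$ and
$e_{0}-e_{n}$. Put
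$$
\kappa=2(e_{1}-e_{0})+3(e_{0}-e_{n})=2e_{1}+e_{0}-3e_{n}.
$$
Property (a) holds. The space $\p^{+}$ contains both highest weight vectors. Their
sum is a pair $(v,v^{*})$ of nonzero elements with $v^{*}(v)=0$. All such pairs
form one $K_{\C}$-orbit, of dimension $2n-1$. The variety $K_{\C}\p^{+}$ lies in
the null cone of $\p_{\C}$, which has the same dimension. This gives (b).

\subsection{The space $\mathbf{H}^{n}(\mathbb{H})$}

Up to coverings, $K=\mathrm{Sp}(n)\mathrm{Sp}(1)$ and
$M=\mathrm{Sp}(n-1)\mathrm{Sp}(1)$. Let $[p,q]$ be the $\mathrm{Sp}(n-1)$-module
with highest weight $(p,q,0,\dots,0)$. It is understood to be zero when $n=2$ and
$q>0$. Separating the harmonic polynomials on $\n_{1}$ and on $\n_{2}$ we get
$$
\sum_{\ell}S_{\ell}s^{\ell}=\frac1{(1-s^{2})(1-s^{4})}\sum_{p\geqslant q,\ r}
[p,q]\boxtimes\left(\Sym^{p-q}\C^{2}\otimes\Sym^{2r}\C^{2}\right)s^{p+q+2r}.
$$

Now $\p_{\C}=\C^{2n}\otimes\C^{2}$, and the noncompact roots are $\pm e_{i}\pm
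e_{0}$. The highest weight $e_{1}+e_{0}$ occurs in $\p_{\C}$, and $e_{1}+e_{2}$
occurs in its symmetric square. Put
$$
\kappa=(e_{1}+e_{0})+2(e_{1}+e_{2})=3e_{1}+2e_{2}+e_{0}.
$$
Property (a) holds. The space $\p^{+}$ contains the root vectors for
$e_{1}+e_{0}$ and $e_{2}-e_{0}$. Their sum is a pair of independent vectors of
$\C^{2n}$ that span an isotropic plane. By Witt's theorem such pairs form one
orbit. Its dimension $4n-1$ is again that of the null cone, so (b) holds.

\subsection{The space $\mathbf{H}^{2}(\mathbb{O})$}

Here $K=\mathrm{Spin}(9)$ and $M=\mathrm{Spin}(7)$. The group $M$ acts on $\n_{1}$
by the spin representation and on $\n_{2}$ by the vector representation. Denoting
$M$-modules by their highest weights, we have
$$
\sum_{\ell}S_{\ell}s^{\ell}=\frac1{(1-s^{2})(1-s^{4})}\sum_{p,r}
\left(\tfrac p2,\tfrac p2,\tfrac p2\right)\otimes(r,0,0)\,s^{p+2r}.
$$

The noncompact roots are $\frac12(\pm1,\pm1,\pm1,\pm1)$. The symmetric square of
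$\p_{\C}$ contains the vector representation $\C^{9}$, with highest weight
$e_{1}$. Put $\kappa=\frac12(1,1,1,1)+2e_{1}$. Property (a) holds, and $\p^{+}$ is
the $8$-dimensional sum of the root spaces with first coordinate $\frac12$.

The equivariant quadratic map $\p_{\C}\to\C^{9}$ sends $\p^{+}$ into the isotropic
line of weight $e_{1}$. It is nonzero on $\p^{+}$, because this weight can come
only from two roots of $\p^{+}$. Isotropic lines in $\C^{9}$ form one orbit, of
dimension $7$, and the stabilizer of our line preserves $\p^{+}$. So $\dim
K_{\C}\p^{+}=7+8=15$, which is (b).

\subsection{Proof of Theorem \ref{ThExist}}

Order the noncompact roots by the sign of $\langle\kappa,\beta\rangle$. Let
$\delta_{c}$ and $\delta_{n}$ be the half-sums of the positive compact and
noncompact roots. For a large integer $k$ put
$$
\xi=k\kappa+\delta_{c}-\delta_{n}.
$$
If a compact root is orthogonal to $\kappa$, its reflection preserves the positive
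noncompact roots, so the root is orthogonal to $\delta_{n}$. Hence $\xi$ is
positive on all positive roots. It is the Harish-Chandra parameter of a discrete
series representation $\pi$ with lowest $K$-type $k\kappa$ \cite{Kn}. We use three
known facts about $\pi$.

First, $\pi$ is integrable as soon as
$$
|\langle\xi,\beta\rangle|>\frac12\sum_{\alpha>0}|\langle\alpha,\beta\rangle|
$$
for all noncompact roots $\beta$ \cite{HS2}. By (a) we can fix $k$ so that this
holds. Second, for an integrable representation $m(\pi)=c_{1}\vol X$, where
$c_{1}>0$ is its formal degree, suitably normalized \cite{Lan}. Third, the
Gelfand--Kirillov dimension of $\pi$ is $\dim K_{\C}\p^{+}$ \cite{Yam}. By (b) it
equals $\dim\n$.

The $K$-type $k\kappa$ has an $M$-fixed vector. By Lemma \ref{LemGrowth}, $\pi$
is large and some composition factor $L$ of $J(\pi)$ of positive rank has
$L^{M}\ne0$.

Let $\mathfrak{t}$ be a Cartan subalgebra of $\mathfrak{m}$. The parameter $\xi$
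differs from the half-sum of all positive roots by an element of the root
lattice. So all weights of $\mathfrak{t}\oplus\mathbb{R}\Lambda$ on the
composition factors of $J(\pi)$ lie in the root lattice. In particular the
exponents of $\pi$ lie in $\Z=\rho+\Z$. Theorem \ref{ThJ} now gives $L\cong
L_{\pi}$.

In our three cases $\varepsilon=\Ad_{m_{0}}$ for some $m_{0}\in\exp\mathfrak{t}$.
Indeed, $m_{0}$ is the central element $-1$ of $\mathrm{U}(n-1)$,
$\mathrm{Sp}(n-1)$ or $\mathrm{Spin}(7)$. Hence an element of the root lattice that
vanishes on $\mathfrak{t}$ takes an even value at $\Lambda$. Thus there is a
nonzero vector $v\in(L_{\pi})^{M}_{-2j_{0}}$ for some integer $j_{0}$.

The module $L_{\pi}$ is torsion-free, so the map $Y\mapsto Yv$ is injective on
$U(\nb)^{M}$. The squared norms on $\nb_{1}$ and $\nb_{2}$ are algebraically
independent $M$-invariants of degrees $2$ and $4$. So the component of degree $2i$
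in $U(\nb)^{M}$ has dimension at least $i/2$. By (\ref{count}),
$$
b(-2j)\geqslant m(\pi)\dim(L_{\pi})^{M}_{-2j}\geqslant
\tfrac12c_{1}(j-j_{0})\vol X .\eqno\square
$$

\section{Connection with correlation functions}\label{SecCorr}

For $f_{1},f_{2}\in C^{\infty}(SX)$ consider the Laplace transform of the
correlation function,
$$
\hat C(z)=\int_{0}^{\infty}e^{-zt}\int_{SX}(f_{1}\circ\varphi_{-t})\,f_{2}\;dt,
\qquad\RE z>0,
$$
where the inner integral is taken with respect to the Liouville measure. By
Proposition \ref{PrRes} and Theorem \ref{ThAll}, all poles of its continuation
have order at most two. Double poles can occur only at $-\rho,-\rho-1,\dots$. The
coefficient of $(z-\lambda)^{-2}$ is a bilinear form in $(f_{1},f_{2})$ of rank
$b(\lambda)$. By Theorem \ref{ThExist}, if the curvature of $X$ is not constant,
this form is nonzero at every sufficiently negative even integer. No assumption
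on the Laplace spectrum of $X$ is needed for this.

\appendix
\section{Proof of Lemma \ref{LemKey}}\label{AppA}

Since $\rk\cP=\rk\cD$, it is enough to consider the cokernel. Suppose that its rank
is positive. Map the cokernel nontrivially to the division ring of fractions of
$U(\nb)$, clear denominators on the right, and take a homogeneous component. This
gives a nonzero homogeneous $U(\nb)$-linear map $\theta:\cD\to U(\nb)$ that
vanishes on $\im\bar\Xi$.

Regard elements of $U(\nb)$ as left invariant differential operators on $\bar N$.
For a polynomial $p$ on $\bar N$ define a $V_{\sigma}^{*}$-valued polynomial $Tp$
by
$$
\langle v,Tp\rangle=\theta(1\otimes v)\,p,\qquad v\in V_{\sigma}.
$$
Then $T$ is a nonzero homogeneous differential operator, and
$u(Tp)=(\theta(u)p)(e)$ for all $u\in\cD$. By (\ref{residue}),
\begin{equation}\label{orth}
\int_{\Sigma}\langle F,Tp\rangle\,d\omega=0
\end{equation}
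whenever $F\in\cP$ and $p$ are homogeneous and $\deg Tp=2\nu+\deg F$. Here $\deg
Tp$ means $\deg p$ minus the degree of $T$. Fix $p$. We remove the condition on
the degree of $F$ in three steps.

First let $\deg Tp\equiv2\nu+\deg F\pmod{4\rho}$. For every large integer $j$
there is an integer $j'\geqslant0$ such that the pair $(\gamma')^{j'}F$,
$\gamma^{j}p$ satisfies the condition on degrees. By Lemma \ref{LemGauge},
$\gamma'\circ\iota=1$ on $\Sigma$. So
$$
\int_{\Sigma}\langle F,T(\gamma^{j}p)\rangle\,d\omega=0
$$
for all large $j$. By the Leibniz rule and the equality $\gamma|_{\Sigma}=1$, the
left hand side is a polynomial in $j\geqslant0$. It therefore vanishes at $j=0$,
which is (\ref{orth}).

Next let $\deg Tp\equiv\deg F\pmod2$. Let $\psi$ be the squared norm of the
$\n_{1}$-coordinate on $N$, a polynomial of degree two. Since $2\nu$ and $4\rho$
are even, there is an integer $i\geqslant0$ such that the first step applies to
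$\psi^{i+2\rho j}F$ for all $j\geqslant0$. By the Weierstrass theorem,
$$
\int_{\Sigma}\left(\psi^{i}f(\psi^{2\rho})\right)\circ\iota\;\langle
F,Tp\rangle\,d\omega=0
$$
for every continuous function $f$. We can choose a sequence of functions $f$ for
which $\psi^{i}f(\psi^{2\rho})$ tends boundedly to $1$ on the set $\{\psi>0\}$.
Since $\psi\circ\iota>0$ almost everywhere on $\Sigma$, we obtain (\ref{orth})
again.

Finally let $\deg Tp\not\equiv\deg F\pmod2$. Then the integrand in (\ref{orth}) is
odd under $\varepsilon$, by (\ref{parity}) and (\ref{onSigma}).

Thus (\ref{orth}) holds for all $F\in\cP$. By (\ref{onSigma}) and the
Stone--Weierstrass theorem, the restrictions of these $F$ are dense in
$C(\Sigma,V_{\sigma})$. So $Tp$ vanishes on $\Sigma$, and by homogeneity $Tp=0$.
Since $p$ was arbitrary, $T=0$. This is a contradiction.\hfill$\square$

\section{Proof of Lemma \ref{LemGrowth}}\label{AppB}

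Let $V$ be the Harish-Chandra module of the contragredient of $\pi$. It is simple,
has Gelfand--Kirillov dimension $\dim\n$, and contains a nonzero $M$-fixed vector
$v$. By the Casselman--Osborne theorem \cite{Wal}, $V=U(\n)V_{0}$ for a finite
dimensional $K$-stable subspace $V_{0}$.

We first show that $V$ is torsion-free over $U(\n)$. Let $V'$ be the torsion
submodule. The $\n$-module $\g\otimes V'$ has a finite filtration with quotients
isomorphic to $V'$, so it is a torsion module. Hence $\g V'\subset V'$, and $V'$
is $0$ or $V$.

Write $U_{\leqslant j}=\bigoplus_{\ell\leqslant j}U_{\ell}$, and choose
$C\geqslant2$ with $\Lambda V_{0}\subset U_{\leqslant C}V_{0}$. By the Iwasawa
decomposition and the Poincar\'e--Birkhoff--Witt theorem, any product of $j$
elements of $\g$ maps $V_{0}$ into $U_{\leqslant Cj}V_{0}$. If $V'=V$, the
dimension of the latter space is $O(j^{\dim\n-1})$. This contradicts the
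assumption on the Gelfand--Kirillov dimension. So $V'=0$, and $U(\n)v\cong U(\n)$
as an $M$-module.

The Artin--Rees lemma for $U(\n)$ \cite{SW} gives an integer $C'$ such that
$$
U(\n)v\cap\n^{j+C'}V\subset\n^{j}U(\n)v=\bigoplus_{\ell\geqslant j}U_{\ell}v
$$
for all $j$. Let $d\geqslant1$ be the Krull dimension of $S(\n)^{M}$. Then
$$
\dim\left(V/\n^{j+C'}V\right)^{M}\geqslant\sum_{\ell<j}\dim S_{\ell}^{M}\geqslant
c_{2}j^{d}
$$
for some $c_{2}>0$. The space $\n^{i}V/\n^{i+1}V$ is a quotient of $U_{i}\otimes
V/\n V$. So the eigenvalues of $\Lambda$ on $(V/\n^{j}V)^{*}$ have real parts at
least $-j-O(1)$. By Proposition \ref{PrJ},
\begin{equation}\label{lower}
\dim J(\pi)^{M}_{\geqslant-T}\geqslant c_{3}T^{d}
\end{equation}
for some $c_{3}>0$ and all large $T$.

Now let $L$ be a composition factor of $J(\pi)$ of rank zero. Filter it by
applying the standard filtration of $U(\nb)$ to its top $\Lambda$-eigenspace. The
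associated graded module $\mathrm{gr}L$ is a finitely generated $S(\nb)$-module,
isomorphic to $L$ as an $MA$-module. By (\ref{rank}) it is a torsion module.

Its annihilator is a nonzero $M$-stable ideal. Take a nonzero finite dimensional
$M$-submodule of this ideal, with a basis $f_{1},\dots,f_{r}$ orthonormal for an
invariant Hermitian form. Then $\sum f_{i}\bar f_{i}$ is a nonzero $M$-invariant
element of the ideal. Hence $(\mathrm{gr}L)^{M}$ is a finitely generated torsion
module over the domain $S(\nb)^{M}$, and
$$
\dim L^{M}_{\geqslant-T}=O(T^{d-1}).
$$
The module $J(\pi)$ has finite length. So (\ref{lower}) shows that some
composition factor of positive rank has nonzero $M$-invariants.\hfill$\square$

\end{document}
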